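\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pk}{\mathfrak{a}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The dimension of the limit aggregate in long-range DLA}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Diffusion Limited Aggregation (DLA) on $\Z^d$ driven by a random walk whose step distribution decays like $|x|^{-d-\alpha}$. We show that the limit aggregate has zero density whenever $\alpha<d+2$, and we compute its upper mass dimension whenever $\alpha\le\max\{3,d\}$. The dimension is $\max\{d-\alpha,d/2\}$ for $\alpha\le2$ and $\max\{d-2,(d+\alpha-2)/2\}$ for $\alpha\ge2$. For $d=1$ this answers questions of Amir, Angel, Benjamini and Kozma, and shows that the dimension need not be the reciprocal of the growth exponent.
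\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In Diffusion Limited Aggregation (DLA), due to T. A. Witten and L. M. Sander \cite{WS}, particles arrive one at a time along random walk paths from infinity and stick to a growing cluster. In the long-range version of G. Amir, O. Angel, I. Benjamini and G. Kozma \cite{AABK} the walk has unbounded steps. One starts from $A_0=\{0\}$ and sets $A_{n+1}=A_n\cup\{a_{n+1}\}$, where $a_{n+1}$ is the site from which a walk coming from infinity first jumps into $A_n$ (Section \ref{sec:def} contains the formal definition). The \emph{limit aggregate} is $A_\infty=\bigcup_nA_n$.

On $\Z$, for steps with tail exponent $\alpha>2$, the set $A_\infty$ was studied by G. Amir \cite{Amir}. Two questions about the range $0<\alpha<2$ are left open in the introductions of both \cite{AABK} and \cite{Amir}. Can $A_\infty$ be all of $\Z$, as it is for a certain walk with $\alpha=0$? And if $\diam A_n=n^{\lambda+o(1)}$, is it true that
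\begin{equation}\label{eq:question}
	|A_\infty\cap[-r,r]|=r^{1/\lambda+o(1)}\,?
\end{equation}
The difficulty is that a region may keep collecting particles long after the aggregate has grown past it.

We work on $\Z^d$ for any $d\ge1$. Write $|x|$ for the sup norm, $B_r(z)=\{x\in\Z^d:|x-z|\le r\}$ and $B_r=B_r(0)$. Fix $\alpha>0$ and a symmetric probability measure $p$ on $\Z^d$, the step distribution, such that for some $c,C\in(0,\infty)$
\begin{equation}\label{eq:p}
	c|x|^{-d-\alpha}\le p(x)\le C|x|^{-d-\alpha},\qquad\forall x\ne0 .
\end{equation}
Define
\[
	\gamma=\min\{\alpha,2\},\qquad \theta=\max\Big\{0,\frac{\alpha+\gamma-d}2\Big\},
\]
\[
	D=d-\gamma+\theta=\max\Big\{d-\gamma,\frac{d+\alpha-\gamma}2\Big\}.
\]
Note that $\theta<\alpha$, and that $D<d$ exactly when $\alpha<d+2$.

Our main result identifies $D$ as the dimension of the limit aggregate.

\begin{theorem}\label{thm:main}
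	Let $d\ge1$ and assume \eqref{eq:p}.
	\begin{enumerate}[(a)]
		\item Almost surely $|A_\infty\cap B_r|\le r^{D+o(1)}$. In particular, $A_\infty$ has zero density if $\alpha<d+2$. If $\alpha>d-\gamma$ and $\alpha\ne2$, then moreover $\BE|A_\infty\cap B_r|\le Cr^D$ for all $r\ge1$.
		\item If $d-\gamma\le\alpha\le\max\{3,d\}$, then almost surely $|A_\infty\cap B_r|=r^{D+o(1)}$.
		\item If $\alpha<d-\gamma$, then almost surely
		\[
			\limsup_{r\to\infty}\frac{\log|A_\infty\cap B_r|}{\log r}=D .
		\]
	\end{enumerate}
\end{theorem}

For $d=1$ and $0<\alpha<2$ we have $D=\max\{1-\alpha,1/2\}$, so $A_\infty$ is almost surely not $\Z$. For $1/2\le\alpha<2$ the exponent $1/2$ is the one predicted by \eqref{eq:question} with the value $\lambda=2$ proved or conjectured in \cite{AABK}. For $\alpha<1/2$ the relation \eqref{eq:question} is false. Indeed, if $p(x)\sim c|x|^{-1-\alpha}$ then $\diam A_n\ge n^{1/\alpha-o(1)}$ by \cite[Theorem 1]{AAK}, so \eqref{eq:question} would give an exponent of at most $\alpha$, whereas $D=1-\alpha$.

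For $d=2$ the dimension is $2-\alpha$ for $\alpha\le1$, it is $1$ for $1\le\alpha\le2$, and it is $\alpha/2$ for $2\le\alpha\le3$. The last range includes walks that converge to Brownian motion.

The principal tool is a screening estimate, which bounds the total exposure of a ball to incoming particles. Let $u_A(x)$ be the intensity of visits to $x$ by a walk from infinity before it hits $A$. It is convenient to use a continuous time version $(A(t))_{t\ge0}$ of the process, in which $x$ is added at rate $u_t(x)\sum_{a\in A(t)}p(x-a)$, where $u_t=u_{A(t)}$. We write $\BP_A$ and $\BE_A$ when $A(0)=A$, and omit the index when $A=\{0\}$. For a finite set $Q$, let $u[Q]$ be the average of the function $u$ over $Q$.

\begin{theorem}\label{thm:screen}
	Let $\eta>0$ satisfy $\theta\le\eta<\alpha$. There exists $C<\infty$ such that for every finite set $A$ containing $0$ and every $r\ge1$
	\[
		\BE_A\int_0^\infty u_t[B_r]\,dt\le Cr^\eta .
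	\]
\end{theorem}

For the lower bounds we also need to know that the aggregate does not leave $B_r$ much before time $r^\theta$.

\begin{theorem}\label{thm:speed}
	Assume that $d\ge\gamma$ and $d-\gamma<\alpha\le\max\{3,d\}$, and let $\ep>0$. Almost surely, $A(r^{\theta-\ep})\subset B_r$ for all sufficiently large $r$.
\end{theorem}

\section{Discussion and open problems}

For nearest-neighbour DLA on $\Z^d$, $d\ge2$, it is not known whether $A_\infty$ has zero density. H. Kesten \cite{Kesten} bounded the growth rate from above, see also \cite{BY}, and A. Dembo and M. Junge \cite{DJ} recently proved that a positive fraction of the sites stay vacant. For the long-range model, all the rigorous work we know of concerns $d=1$. The diameter is studied in \cite{AABK,AAK}. Amir \cite{Amir} proved that $A_\infty$ has positive density for $\alpha>3$, and proved the case $d=1$, $2<\alpha<3$ of Theorem \ref{thm:main}(b). His penetration estimates use the order of $\Z$ and the finite variance of the steps.

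Our starting point is the work of E. B. Procaccia, R. Rosenthal and Y. Zhang \cite{PRZ} on DLA in a wedge. They control the particles that arrive late in a ball by a sum over geometrically growing outer scales. Each term is the number of particles available at that scale times the probability of penetrating from it, and the sum converges when the screening exponent exceeds the counting exponent. In a wedge the screening comes from a small opening angle. Here we show that the aggregate supplies it: a cube that has received enough exposure has particles in all of its subcubes, each of these starts a cluster that shields its subcube, and from then on the cube is hard to penetrate. We also borrow from \cite{PRZ} the way of proving a Beurling estimate, namely by comparing with Brownian motion across one annulus of large fixed ratio and iterating.

The following heuristic explains the value of $D$. A subset of $B_r$ needs about $r^{d-\gamma}$ points to intercept the walk. This kind of opacity bound is familiar in physics, see \cite{BW}. On the other hand, collecting $N$ particles in $B_r$ takes an exposure of about $Nr^{\gamma-d}$, during which about $N^2r^{\gamma-d-\alpha}$ particles are glued at distance of order $r$ from the site they tried to jump to. Hence particles spread over the ball once $N$ exceeds $r^{(d+\alpha-\gamma)/2}$. The ball closes when both thresholds have been passed. The count of long jumps comes from \cite{AABK}, and the picture of distant particles starting their own copies of the aggregate is due to Amir, Angel and Kozma \cite{AAK}. They make it rigorous for $d=1$ and $\alpha<1/3$ by showing that the copies do not interact. We need no such decoupling, because our induction is uniform over all initial sets. The proof of Theorem \ref{thm:speed} combines Kesten's use of the Beurling estimate with a multi-scale argument of a type common in long-range percolation, compare \cite{CD}.

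We record two further consequences, proved in Section \ref{sec:main}. The first gives exact growth exponents in dimension two and higher.

\begin{corollary}\label{cor:diam}
	If $d\ge2$ and $d-\gamma\le\alpha\le\max\{3,d\}$, then almost surely $\diam A_n=n^{1/D+o(1)}$.
\end{corollary}

Call the site that a particle tried to jump to its \emph{parent}. The resulting tree was introduced in \cite{Amir}, where its degrees were studied for walks of finite variance on $\Z$.

\begin{corollary}\label{cor:degree}
	For every $d\ge1$ and $\alpha>0$, the expected number of children of $a_n$ is bounded uniformly in $n$. In particular, the tree is almost surely locally finite.
\end{corollary}

Theorem \ref{thm:main} leaves two gaps. For $\max\{3,d\}<\alpha<d+2$ we have only the upper bound. For $\alpha<d-\gamma$ we have the lower bound only along a sequence of radii, since we cannot exclude that a ball is occasionally shielded from the outside before it has become opaque itself.

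\begin{conjecture}
	The upper limit in Theorem \ref{thm:main}(c) is a limit.
\end{conjecture}

Our estimates bound the number of late particles in a ball but not the time at which the last one arrives. We expect the analogue of the main theorem of \cite{PRZ} to hold.

\begin{conjecture}
	If $\alpha\le\max\{3,d\}$, there exists $b<\infty$ such that almost surely $A_\infty\cap B_r=A_{\lfloor r^b\rfloor}\cap B_r$ for all sufficiently large $r$.
\end{conjecture}

\section{Formal definition of the long-range DLA process}\label{sec:def}

Constants $c,C\in(0,\infty)$ may change from line to line. They depend on $p$ and on exponents that have been fixed, and never on the set $A$.

Let $(X_t)_{t\ge0}$ be the random walk that takes steps of law $p$ at rate one. Denote its law by $\bP^x$, let $p_t(x)=\bP^0(X_t=x)$, and let
\[
	Lf(x)=\sum_yp(y)\big(f(x+y)-f(x)\big)
\]
be its generator. The time needed to travel a distance $s\ge1$ is of order
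\[
	\Phi(s)=\Big(\sum_yp(y)\min\{1,|y|^2/s^2\}\Big)^{-1}.
\]
This function is continuous and nondecreasing. By \eqref{eq:p} it is comparable to $s^\gamma$ if $\alpha\ne2$ and to $s^2/\log(2s)$ if $\alpha=2$. Hence, for $k,s\ge1$,
\begin{equation}\label{eq:Phi}
	\frac{cs^\gamma}{\log(2s)}\le\Phi(s)\le Cs^\gamma,\qquad ck^{\gamma/2}\le\frac{\Phi(ks)}{\Phi(s)}\le k^2 .
\end{equation}
The next lemma collects standard estimates. A proof is included in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:rw}
	For all $s\ge1$, $t\ge0$ and $x\in\Z^d$:
	\begin{enumerate}[(a)]
		\item $\bP^0(\sup_{v\le t}|X_v|>s)\le Ct/\Phi(s)$.
		\item $p_t(x)\le Cs^{-d}$ if $t\ge\Phi(s)/2$, and $p_{\Phi(s)}(x)\ge cs^{-d}$ if $|x|\le cs$.
		\item $p_t(x)\le C(1+t^{1/\gamma}+|x|)^{-d}$.
		\item If $d>\gamma$, the walk is transient and its Green function satisfies $G(x)\le C(1+|x|)^{\gamma-d}$. If $d\le\gamma$, it is recurrent and its potential kernel satisfies $\pk(x)\le C(1+|x|)^{\gamma-d}\log(2+|x|)$.
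	\end{enumerate}
\end{lemma}

Let $A\subset\Z^d$ be finite and nonempty. In the transient case, let $u_A(x)$ be the probability that the walk started from $x$ is never in $A$. For $a\in A$, the number $Lu_A(a)$ is the escape probability from $a$. Thus $\sum_{a\in A}Lu_A(a)=\capa(A)\le|A|$, and the last exit decomposition reads
\begin{equation}\label{eq:lastexit}
	1-u_A(x)=\sum_{a\in A}G(x-a)Lu_A(a).
\end{equation}

In the recurrent case, let $g_A(y,x)$ be the expected time spent at $x$ before hitting $A$ by the walk started from $y$, and let $u_A(x)=\lim_{y\to\infty}g_A(y,x)$. For $d=1$, a limit as $y\to\infty$ means the average of the limits at $+\infty$ and $-\infty$. We use the following facts from \cite[Chapters III and VII]{Spitzer}: $L\pk=\mathbf 1_{\{0\}}$, the differences $\pk(y+x)-\pk(y)$ are bounded in $y$ and have limit zero in this sense, and the hitting distribution of $A$ from $y$ converges to a probability measure $\mathcal H_A$. Fix $a\in A$. Optional stopping for the function $y\mapsto\pk(y-a)-\pk(y-x)$ shows that $u_A(x)$ exists and that
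\[
	u_A(x)=\sum_{a'\in A}\mathcal H_A(a')\big(\pk(x-a')-\pk(a-a')\big).
\]
Hence $Lu_A=\mathcal H_A$ and $u_{\{a\}}(x)=\pk(x-a)$.

In both cases $u_A\ge0$, $u_A=0$ on $A$, $Lu_A=0$ outside $A$, and $u_A$ decreases when $A$ increases. Comparing $A$ with a single point gives
\begin{equation}\label{eq:apriori}
	u_A(a+y)\le C(1+|y|)^{\max\{\gamma-d,0\}}\log(2+|y|),\qquad\forall a\in A,\ y\in\Z^d.
\end{equation}

The process $(A(t))_{t\ge0}$ is the Markov chain in which, from the state $A$, a particle is born at $x$ with parent $a\in A$ at rate $u_A(x)p(x-a)$. The rate of births in a set $B$ is
\[
	\nu_A(B)=\sum_{x\in B}\sum_{a\in A}u_A(x)p(x-a),
\]
and we write $\nu_t=\nu_{A(t)}$. The total rate is $\sum_{a\in A}Lu_A(a)$. It equals $\capa(A)$ in the transient case and $1$ in the recurrent case, so there is no explosion. We define $(A_n)_{n\ge0}$ to be the jump chain. For $d=1$ its transition probabilities are the gluing measures of \cite[Section 2]{AABK} and \cite[Section 2]{AAK}. For stopping times $\sigma\le\tau$, possibly infinite,
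\begin{equation}\label{eq:comp}
	\BE_A\big|(A(\tau)\setminus A(\sigma))\cap B\big|=\BE_A\int_\sigma^\tau\nu_t(B)\,dt .
\end{equation}

We end the section with a bound on the number of particles that a ball can receive for a given exposure.

\begin{lemma}\label{lem:count}
	For every finite nonempty $A$, every $z\in\Z^d$ and every $r\ge1$
	\[
		\nu_A(B_r(z))\le\frac C{\Phi(r)}\sum_yu_A(y)\Big(1+\frac{|y-z|}r\Big)^{-d-\alpha}.
	\]
\end{lemma}

\begin{proof}
	Take $z=0$. Since $\sum_{|y|>r}p(y)\le1/\Phi(r)$, parents outside $B_{2r}$ contribute at most $\Phi(r)^{-1}\sum_{x\in B_r}u_A(x)$. Let $\varphi(x)=\varphi_0(x/r)$, where $\varphi_0\ge0$ is a fixed smooth function that equals $1$ on $[-2,2]^d$ and vanishes outside $[-3,3]^d$. As $Lu_A\ge0$ and $p$ is symmetric, parents in $B_{2r}$ contribute at most
	\[
		\sum_{a\in A\cap B_{2r}}Lu_A(a)\le\sum_x\varphi(x)Lu_A(x)=\sum_yu_A(y)L\varphi(y).
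	\]
	Writing $L\varphi(y)=\frac12\sum_xp(x)(\varphi(y+x)+\varphi(y-x)-2\varphi(y))$ shows that $|L\varphi|\le C/\Phi(r)$. For $|y|>6r$ we have $L\varphi(y)\le Cr^d|y|^{-d-\alpha}\le C\Phi(r)^{-1}(|y|/r)^{-d-\alpha}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

In this section we take Theorems \ref{thm:screen} and \ref{thm:speed} for granted.

Let $\eta$ be as in Theorem \ref{thm:screen}. By \eqref{eq:comp} and Lemma \ref{lem:count},
\[
	\BE|A_\infty\cap B_r|\le1+\frac{Cr^d}{\Phi(r)}\sum_{i\ge0}2^{-i\alpha}\,\BE\int_0^\infty u_t[B_{2^ir}]\,dt\le1+\frac{Cr^{d+\eta}}{\Phi(r)} .
\]
Markov's inequality and the Borel--Cantelli lemma along $r=2^k$, with $\eta$ arbitrarily close to $\theta$, give the almost sure bound in part (a). If $\alpha>d-\gamma$ then $\theta>0$ and we may take $\eta=\theta$, which gives the bound on the expectation.

In part (c) the walk is transient and $D=d-\gamma$. By Theorem \ref{thm:screen}, almost surely $\int_0^\infty u_t(x)\,dt<\infty$ for every $x$. Now $u_t(x)$ decreases to the probability that an independent walk from $x$ never visits $A_\infty$, so this probability is zero for every $x$. The walk therefore visits $A_\infty$ infinitely often, and Lemma \ref{lem:rw}(d) gives
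\[
	\sum_{a\in A_\infty}(1+|a|)^{\gamma-d}\ge c\sum_{a\in A_\infty}G(a)=\infty .
\]
This sum would be finite if $|A_\infty\cap B_r|\le r^{D-\ep}$ for some $\ep>0$ and all large $r$. Together with (a), this proves (c).

For part (b) we need to convert time into a number of particles.

\begin{lemma}\label{lem:mass}
	Assume $d>\gamma$ and let $\ep>0$. Almost surely, $|A(t)|\ge t^{1+(d-\gamma)/(\theta+\ep)}$ for all sufficiently large $t$.
\end{lemma}

\begin{proof}
	By Lemma \ref{lem:rw}(d), the average of $G(\cdot-a)$ over $B_r$ is at most $Cr^{\gamma-d}$, uniformly in $a$. So by \eqref{eq:lastexit} there is $c_1>0$ such that $u_t[B_r]\ge1/2$ before the time $T_r=\inf\{t:\capa(A(t))>c_1r^{d-\gamma}\}$. Theorem \ref{thm:screen} gives $\BE T_r\le Cr^\eta$. By Borel--Cantelli along $r=2^k$, almost surely $T_r\le r^{\theta+\ep/2}$ for all large $r$. Capacity is monotone, and hence $\capa(A(t))\ge c_1t^{(d-\gamma)/(\theta+\ep/2)}$ for all large $t$. Finally, $|A(t)|-1$ is a unit rate Poisson process evaluated at $\int_0^t\capa(A(v))\,dv$, and the claim follows from the law of large numbers.
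\end{proof}

We claim that under the assumption of part (b), for every $\ep>0$, almost surely
\begin{equation}\label{eq:inside}
	A_{\lfloor r^{D-\ep}\rfloor}\subset B_r\qquad\text{for all sufficiently large }r.
\end{equation}
Together with (a) this proves (b). There are four cases.

(1) \emph{$d=\gamma$.} The total rate is $1$ and $D=\theta$, so \eqref{eq:inside} follows from Theorem \ref{thm:speed} and the law of large numbers.

(2) \emph{$d>\gamma$ and $\alpha>d-\gamma$.} Here $\theta>0$. Apply Theorem \ref{thm:speed} and Lemma \ref{lem:mass} with a small $\delta>0$ in place of $\ep$. For large $r$, the set $A(r^{\theta-\delta})$ is contained in $B_r$ and has at least $r^{(\theta-\delta)(1+(d-\gamma)/(\theta+\delta))}$ points. The exponent tends to $D$ as $\delta\to0$.

(3) \emph{$\alpha=d-\gamma$.} Here the walk is transient, $\theta=0$ and $D=\alpha$. For small $\delta>0$ put $T=r^\delta$, $k=\lfloor r^{2\delta}\rfloor$, $\ell=r^{1-2\delta}$ and $n=\lfloor\ell^\alpha r^{-2\delta}\rfloor$. Since $u_t\le1$, the probability that one of $a_1,\dots,a_n$ is born by time $T$ at distance more than $\ell$ from its parent is at most $CnT\ell^{-\alpha}\le Cr^{-\delta}$. Each particle has children at rate at most $1$, so the probability that generation $k$ is reached by time $T$ is at most $T^k/k!$. Both bounds are summable along dyadic $r$, and Lemma \ref{lem:mass} gives $|A(T)|>n$ for large $r$. Thus $A_n\subset B_{k\ell}\subset B_r$ for all large dyadic $r$, which implies \eqref{eq:inside}.

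(4) \emph{$d<\gamma$}, that is, $d=1$ and $1<\alpha\le3$. For $2<\alpha\le3$ it is proved in \cite{AABK} that $\diam A_n=n^{2/(\alpha-1)+o(1)}$ almost surely, for every symmetric walk whose tails are comparable to $t^{-\alpha}$ (the result is restated in this form in \cite{Amir}). This gives \eqref{eq:inside}. For $1<\alpha\le2$ we have $D=1/2$, and we argue as in \cite{AABK}. Let $\ell_i$ be the distance from $a_i$ to its parent. By \eqref{eq:apriori}, $\BP(\ell_i=k)\le Cik^{-2}\log(2+k)$. Hence, for $r\ge2$,
\[
	\BP(A_n\not\subset B_r)\le\frac1r\sum_{i=1}^n\BE\min\{\ell_i,r\}\le\frac{Cn^2\log^2r}r,
\]
and \eqref{eq:inside} follows from Borel--Cantelli. \qed

\medskip

Corollary \ref{cor:diam} follows from \eqref{eq:inside} and from part (a), since $n\le|A_\infty\cap B_{\diam A_n}|$. For Corollary \ref{cor:degree}, apply the strong Markov property at the birth of $a_n$ and translate $a_n$ to the origin. The expected number of its children is then $\sum_yp(y)\BE_A\int_0^\infty u_t(y)\,dt$ for some $A\ni0$. By Theorem \ref{thm:screen} this is at most $C\sum_{i\ge0}2^{i(\eta-\alpha)}$.

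\section{The screening estimate}

This section contains the proof of Theorem \ref{thm:screen}. We call $\int u_t[Q]\,dt$ the exposure of $Q$. The argument has four steps.
\begin{enumerate}[(i)]
	\item If few particles are being born near a cube, then every subcube receives a fixed fraction of the exposure of the cube. The fraction does not depend on the ratio of their sides.
	\item Once there are many particles near a cube, a small exposure of a subcube suffices to put a particle in it.
	\item By induction on the scale, a cube of side $s$ that contains a particle absorbs particles in proportion to its exposure, apart from a total exposure of $Cs^\eta$.
	\item Applying (ii) and (iii) to very small subcubes shows that only a small fraction of the exposure at larger scales reaches a cube. We then sum over these scales.
\end{enumerate}

\subsection{Proof of Theorem \ref{thm:screen} - Key lemmas and the sum over scales}

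A cube of side $s\in\mathbb N$ is a translate $Q$ of $\{1,\dots,s\}^d$. We write $Q^*=\{x:\dist(x,Q)\le Ms\}$, where $M$ is the integer provided by the following lemma.

\begin{lemma}\label{lem:flat}
	There exist $M\in\mathbb N$, $\kappa>0$ and $C_0<\infty$, depending only on $p$, such that for every finite nonempty $A$ and every cube $Q$ of side $s$
	\[
		\sum_{x\in Q}\big(\kappa u_A[Q]-u_A(x)\big)_+\le C_0\Phi(s)\,\nu_A(Q^*).
	\]
\end{lemma}

Fix $\eta$ as in Theorem \ref{thm:screen} and put $C_1=(2M+1)^d$. Using \eqref{eq:Phi}, choose an odd integer $K$ such that
\begin{equation}\label{eq:K}
	K^\eta\ge2(1+1/\kappa)\qquad\text{and}\qquad\Phi(Ks)\ge C_1\Phi(s),\quad\forall s\ge1,
\end{equation}
and set $\Lambda=C_0K^d/\kappa$. In the rest of this section constants may depend on $K$. For a cube $Q$ of side $s$ define
\[
	F_t(Q)=\Big(u_t[Q]-\Lambda\Phi(s)s^{-d}\nu_t(Q^*)\Big)_+ .
\]
This is the part of the exposure that is not accounted for by births near $Q$. Let
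\[
	V_j=\sup\BE_A\int_0^\infty F_t(Q)\,dt,
\]
where the supremum is over all cubes $Q$ of side $K^j$ and all finite sets $A$ that meet $Q$.

\begin{lemma}\label{lem:two}
	Let $Q$ be a cube of side $S=K^j$, let $A$ meet $Q$ and let $N\ge1$.
	\begin{enumerate}[(a)]
		\item If $\tau$ is a stopping time such that $|A(t)\cap Q^*|<N$ for all $t<\tau$, then
		\[
			\BE_A\int_0^\tau u_t[Q]\,dt\le V_j+\Lambda\Phi(S)S^{-d}N .
		\]
		\item If $\tau=\inf\{t:|A(t)\cap Q^*|\ge N\}$ and $s=K^i$ with $0\le i\le j$, then
		\[
			\BE_A\int_\tau^\infty\Big(u_t[Q]-C_1\Lambda\Phi(s)S^{-d}\nu_t(Q^*)\Big)_+dt\le V_i+C\Big(\frac Ss\Big)^d\frac{S^\alpha}N .
		\]
	\end{enumerate}
\end{lemma}

We will use $N=N(S):=S^{(d+\alpha-\gamma)/2}$, which balances the two error terms:
\begin{equation}\label{eq:balance}
	\Phi(S)S^{-d}N(S)+\frac{S^\alpha}{N(S)}\le CS^{(\alpha+\gamma-d)/2}\le CS^\eta .
\end{equation}

\begin{lemma}\label{lem:V}
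	$V_j\le CK^{j\eta}$ for all $j\ge0$.
\end{lemma}

Assuming the three lemmas, we prove the theorem. Let $Q^j$ be the cube of side $K^j$ centred at $0$. Fix $A\ni0$ and $T<\infty$, and put
\[
	h_j=\BE_A\int_0^Tu_t[Q^j]\,dt .
\]
Let $m\in\mathbb N$, to be chosen below, and let $j\ge m$ and $S=K^j$. Add the two parts of Lemma \ref{lem:two}, with $Q=Q^j$, $s=K^{j-m}$, $N=N(S)$ and $\tau$ as in part (b). By \eqref{eq:balance} and Lemma \ref{lem:V},
\[
	h_j\le CK^{md}S^\eta+C_1\Lambda\Phi(s)S^{-d}\,\BE_A\int_0^T\nu_t(Q^*)\,dt .
\]
Since $Q^*\subset B_{(M+1)S}$, Lemma \ref{lem:count} gives
\[
	\nu_t(Q^*)\le\frac{CS^d}{\Phi(S)}\sum_{i\ge0}K^{-i\alpha}u_t[Q^{j+i}].
\]
Also $\Phi(s)/\Phi(S)\le CK^{-m\gamma/2}$ by \eqref{eq:Phi}. Therefore
\begin{equation}\label{eq:sum}
	h_j\le CK^{md}K^{j\eta}+CK^{-m\gamma/2}\sum_{i\ge0}K^{-i\alpha}h_{j+i},\qquad\forall j\ge m,
\end{equation}
where $C$ does not depend on $m$, $T$ or $A$.

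Let $\Theta=\sup_{j\ge m}K^{-j\eta}h_j$. Since $\alpha>\gamma-d$ we have $\theta>\gamma-d$, and so $\eta>\max\{\gamma-d,0\}$. Thus \eqref{eq:apriori} shows that $\Theta\le CT<\infty$. As $\eta<\alpha$, \eqref{eq:sum} gives
\[
	\Theta\le CK^{md}+\frac{CK^{-m\gamma/2}}{1-K^{\eta-\alpha}}\,\Theta .
\]
Choose $m$ so that the coefficient of $\Theta$ on the right is at most $1/2$. Then $\Theta\le2CK^{md}$, uniformly in $T$ and $A$. Let $T\to\infty$. Every ball $B_r$ with $r\ge1$ is contained in a cube $Q^j$ with $j\ge m$ and $K^j\le Cr$, and the theorem follows. \qed

\subsection{Proof of Lemma \ref{lem:flat}}

Let $P^*_t$ be the semigroup of the walk killed on leaving $Q^*$, with kernel $p_t^*(x,y)$. By Lemma \ref{lem:rw}(b) there are constants $M_1\ge1$ and $\kappa>0$ such that $t=\Phi(M_1s)$ satisfies $p_t(y-x)\ge2\kappa s^{-d}$ for all $x,y\in Q$. A path from $x$ to $y$ that leaves $Q^*$ is outside $Q^*$ at some time in $[0,t/2]$ or at some time in $[t/2,t]$. Using the Markov property at $t/2$, and time reversal in the second case,
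\[
	p_t(y-x)-p^*_t(x,y)\le2\,\bP^0\Big(\sup_{v\le t/2}|X_v|>Ms\Big)\sup_zp_{t/2}(z)\le C\frac{\Phi(M_1s)}{\Phi(Ms)}s^{-d}.
\]
By \eqref{eq:Phi} we can choose $M$, independently of $s$, so that this is at most $\kappa s^{-d}$. Then
\begin{equation}\label{eq:killed}
	P^*_tu_A(x)\ge\kappa u_A[Q],\qquad\forall x\in Q .
\end{equation}

The generator of $P^*_t$ is $L^*f(x)=\sum_{y\in Q^*}p(y-x)f(y)-f(x)$, for $x\in Q^*$. Let $g=(L^*u_A)_+$. For $x\in Q^*\setminus A$ we have $L^*u_A(x)\le Lu_A(x)=0$, while for $a\in A\cap Q^*$ we have $L^*u_A(a)=\sum_{y\in Q^*}u_A(y)p(y-a)$. Hence $\sum_xg(x)\le\nu_A(Q^*)$. On $Q^*$,
\[
	P^*_tu_A-u_A=\int_0^tP^*_vL^*u_A\,dv\le\int_0^tP^*_vg\,dv .
\]
The right hand side is nonnegative. Its sum over $Q^*$ is at most $t\nu_A(Q^*)$, because $p_v^*$ is symmetric and substochastic. The lemma follows from \eqref{eq:killed} and $t\le M_1^2\Phi(s)$. \qed

\subsection{Proof of Lemma \ref{lem:two} - Placing particles in subcubes}

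For part (a), we have $u_t[Q]\le F_t(Q)+\Lambda\Phi(S)S^{-d}\nu_t(Q^*)$. The set $Q^*$ contains a particle at time $0$ and fewer than $N$ particles before time $\tau$, so at most $N$ particles are born in it during $(0,\tau]$. The claim follows from \eqref{eq:comp}.

For part (b), partition $Q$ into $(S/s)^d$ cubes $Q'$ of side $s$. The sets $(Q')^*$ are contained in $Q^*$, and each site belongs to at most $C_1$ of them. So the average over $Q'$ of $\Lambda\Phi(s)s^{-d}\nu_t((Q')^*)$ is at most $C_1\Lambda\Phi(s)S^{-d}\nu_t(Q^*)$, while the average of $u_t[Q']$ is $u_t[Q]$. By convexity of the positive part, the integrand in (b) is at most the average of $F_t(Q')$. It therefore suffices to bound $\BE_A\int_\tau^\infty F_t(Q')\,dt$ for a single $Q'$.

Let $\sigma=\inf\{t\ge\tau:A(t)\cap Q'\ne\emptyset\}$. The strong Markov property at $\sigma$ gives $\BE_A\int_\sigma^\infty F_t(Q')\,dt\le V_i$. For $\tau\le t<\sigma$, every site of $Q'$ is vacant and has at least $N$ particles within distance $(M+1)S$. By \eqref{eq:p},
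\[
	\nu_t(Q')\ge cNS^{-d-\alpha}s^d\,u_t[Q']\ge cNS^{-d-\alpha}s^d\,F_t(Q').
\]
At most one particle is born in $Q'$ during $(\tau,\sigma]$. Hence \eqref{eq:comp} gives $\BE_A\int_\tau^\sigma F_t(Q')\,dt\le C(S/s)^dS^\alpha/N$. \qed

\subsection{Proof of Lemma \ref{lem:V} - Induction on the scale}

A cube of side $1$ that meets $A$ is contained in $A$, and $u_t$ vanishes on it. Thus $V_0=0$.

Let $s=K^j$ and $S=Ks$, and let $Q$ be a cube of side $S$ that meets $A$. Put $N=N(S)$ and $\tau=\inf\{t:|A(t)\cap Q^*|\ge N\}$. Since $C_1\Phi(s)\le\Phi(S)$, Lemma \ref{lem:two}(b) and \eqref{eq:balance} give
\begin{equation}\label{eq:after}
	\BE_A\int_\tau^\infty F_t(Q)\,dt\le V_j+CS^\eta .
\end{equation}
To treat the times before $\tau$, choose a cube $Q'\subset Q$ of side $s$ that meets $A$. Keeping only the sites of $Q'$ in Lemma \ref{lem:flat}, we obtain
\[
	\kappa u_t[Q]-u_t[Q']\le C_0\Phi(S)s^{-d}\nu_t(Q^*)=\kappa\Lambda\Phi(S)S^{-d}\nu_t(Q^*).
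\]
In other words, $F_t(Q)\le u_t[Q']/\kappa$. Since $(Q')^*\subset Q^*$, Lemma \ref{lem:two}(a) applies to $Q'$ and $\tau$, and yields
\begin{equation}\label{eq:before}
	\BE_A\int_0^\tau F_t(Q)\,dt\le\frac1\kappa\big(V_j+\Lambda\Phi(s)s^{-d}N\big)\le\frac{V_j}\kappa+CS^\eta .
\end{equation}
Adding \eqref{eq:after} and \eqref{eq:before} and using \eqref{eq:K}, we get $V_{j+1}\le\frac12K^\eta V_j+CK^{(j+1)\eta}$. By induction, $V_j\le2CK^{j\eta}$. \qed

\section{Discrete Beurling estimate and the speed of the aggregate}

We turn to Theorem \ref{thm:speed}. A line of descent that crosses an annulus quickly either contains a long step, which is unlikely, or crosses two much smaller annuli quickly. This gives the theorem when $\theta\le1$. The only case with $\theta>1$ is $d=2$, $2<\alpha\le3$. There we also use that a line of descent without long steps shields its own tip.

\subsection{Proof of Theorem \ref{thm:speed} - Fast crossings}

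An \emph{$s$-chain} is a finite sequence of sites in which consecutive terms are at distance at most $s$. Given $\beta>0$, say that $A$ is \emph{$(z,s,H)$-shaded} if
\[
	u_A(x)\le H\Big(1+\frac{|x-z|}s\Big)^\beta,\qquad\forall x\in\Z^d .
\]
This property is preserved when $A$ grows. We prove the following Beurling estimate in Subsection \ref{subsec:beurling}. G. F. Lawler and V. Limic \cite{LL} obtained the exponent $1/2$ for walks with more than three moments and sets with bounded gaps. Neither assumption holds here.

\begin{Proposition}\label{prop:beurling}
	Let $d=2$, $\alpha>2$ and $0<\beta<1/2$. There exists $C<\infty$ such that the following holds for all $s\ge1$, $S\ge3$ and $H>0$. If $A$ is $(y,S,H)$-shaded and contains an $s$-chain from $y$ to a site at distance at least $S$ from $y$, then
	\[
		u_A(x)\le CH\Big(\frac{s\log S+|x-y|}S\Big)^\beta,\qquad\forall x\in\Z^2 .
	\]
\end{Proposition}

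The letters $\eta$ and $K$ have a new meaning in this section. Fix $\eta\in(0,\theta)$. We choose $\beta\in(0,\min\{\alpha,1/2\})$ and $b\ge0$ such that
\begin{equation}\label{eq:gain}
	\eta<1+b .
\end{equation}
If $d=2$ and $\alpha>2$, then $\theta=\alpha/2\le3/2$, and we take $b=\beta$ close enough to $1/2$. In all other cases $\theta\le1$, and we take $b=0$ and any admissible $\beta$. Fix $J\in\mathbb N$, put $w=2d+4+\alpha$, and let $K\ge20$ be a large integer. Constants do not depend on $K$.

A \emph{lineage} is a sequence of particles $x_0,\dots,x_m$, each of which is the parent of the next. Let $E(z,s,\tau)$ be the event that there is a lineage, all of whose particles are born during $(0,\tau]$, with $|x_0-z|\le s$ and $|x_m-z|>5s$. Define
\[
	q_j=\sup\BP_A\big(E(z,K^j,K^{j\eta-w}/H)\big),
\]
where the supremum is over all $z\in\Z^d$, all $H>0$ and all $(z,K^j,H)$-shaded sets $A$.

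\begin{lemma}\label{lem:cross}
	For all sufficiently large $K$ we have $q_j\le K^{1-w}$ for $0\le j\le J$.
\end{lemma}

\begin{proof}
	For $j=0$ the event requires a birth in $B_1(z)$ by time $K^{-w}/H$. Such births occur at rate at most $CH$, so $q_0\le CK^{-w}$.

	Let $j<J$, $s=K^j$ and $S=Ks$. Let $A$ be $(z,S,H)$-shaded and put $\tau=K^{-w}S^\eta/H$.

	\emph{Long steps.} By Lemma \ref{lem:count} and $\beta<\alpha$, the expected number of particles born in $B_{5S}(z)$ during $(0,\tau]$ is at most $C\tau HS^d/\Phi(S)$. Each of them has children at distance more than $s$ at rate at most $\sum_{|y|>s}p(y)H(6+|y|/S)^\beta\le CHs^{-\alpha}$. So the probability that one of them has such a child by time $\tau$ is at most
	\begin{equation}\label{eq:long}
		C(\tau H)^2\frac{S^ds^{-\alpha}}{\Phi(S)}\le CK^{\alpha-2w}S^{2\eta-2\theta}\log(2S)\le CK^{\alpha-2w}.
	\end{equation}

	\emph{Shading at the smaller scale.} Suppose that $A(t)$ contains an $s$-chain from a site $y\in B_{5S}(z)$ to a site at distance at least $S$ from $y$, and let $|z'-y|\le2s$. Then
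	\begin{equation}\label{eq:shade}
		A(t)\text{ is }(z',s,H')\text{-shaded, where }H'=C_2HK^{-b}\log S
	\end{equation}
	and $C_2$ is a constant. Indeed, $A(t)$ is $(y,S,6H)$-shaded. This gives \eqref{eq:shade} directly when $b=0$, and by Proposition \ref{prop:beurling} when $b=\beta$. Put $\tau'=K^{-w}s^\eta/H'$. By \eqref{eq:gain} and $S\le K^J$, for large $K$
	\begin{equation}\label{eq:times}
		\frac{\tau'}\tau=\frac{K^{b-\eta}}{C_2\log S}\ge\frac{20}K .
	\end{equation}

	\emph{Fast crossings.} Let $\mathcal Z=(z+s\Z^d)\cap B_{6S}(z)$. For $z'\in\mathcal Z$, let $\sigma(z')$ be the first time at which $A(t)$ is $(z',s,H')$-shaded. Call a lineage a \emph{fast crossing} if, for some $z'\in\mathcal Z$, it starts in $B_s(z')$ and ends outside $B_{5s}(z')$, its first particle is born strictly after $\sigma(z')$, and its last particle is born at most $\tau'/2$ after its first. A fast crossing that is completed by time $\tau$ is born within one of the time intervals
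	\[
		\big(\sigma(z')+i\tau'/2,\ \sigma(z')+i\tau'/2+\tau'\big],\qquad z'\in\mathcal Z,\quad 0\le i\le2\tau/\tau' .
	\]
	By \eqref{eq:times} there are at most $CK^{d+1}$ pairs $(z',i)$, and by the strong Markov property each contributes probability at most $q_j$. So the probability that a fast crossing is completed by time $\tau$ is at most $CK^{d+1}q_j$. This bound holds for every initial set.

	Now restart the process at the first time a fast crossing is completed. A fast crossing that begins after this time is also a fast crossing for the restarted process. Hence the probability that two fast crossings occur during $(0,\tau]$, the second beginning after the first has ended, is at most
	\begin{equation}\label{eq:twofast}
		(CK^{d+1}q_j)^2 .
	\end{equation}

	\emph{Conclusion.} Suppose that $E(z,S,\tau)$ occurs and the event bounded in \eqref{eq:long} does not. Take a lineage $x_0,\dots,x_m$ as in the definition of $E(z,S,\tau)$, stopped at its first particle outside $B_{5S}(z)$. It is an $s$-chain. Let $i_0$ be the first index with $|x_{i_0}-z|>3S$, and let $i_{k+1}$ be the first index after $i_k$ with $|x_{i_{k+1}}-x_{i_k}|>7s$. If $i_n$ is the last of these indices, then $5S<3S+s+8sn+7s$, and so $n>K/4-1\ge K/5$.

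	The $n$ pieces $(x_{i_k+1},\dots,x_{i_{k+1}})$, $0\le k<n$, are born during disjoint subintervals of $(0,\tau]$. Fewer than $K/10$ of them take longer than $10\tau/K$. By \eqref{eq:times}, at least two of them take time at most $\tau'/2$. We check that each such piece is a fast crossing. Choose $z'\in z+s\Z^d$ within distance $s$ of $x_{i_k+1}$. Then $|z'-x_{i_k}|\le2s$, so $z'\in\mathcal Z$ and $|x_{i_{k+1}}-z'|>5s$. Since $|x_0-x_{i_0}|>2S$, one of $x_0$ and $x_{i_0}$ is at distance at least $S$ from $x_{i_k}$. Thus \eqref{eq:shade}, with $y=x_{i_k}$, shows that $\sigma(z')$ is no later than the birth of $x_{i_k}$, as required.

	Combining \eqref{eq:long} and \eqref{eq:twofast} with the induction hypothesis,
	\[
		q_{j+1}\le CK^{\alpha-2w}+CK^{2d+4-2w}\le CK^{-w},
	\]
	which is at most $K^{1-w}$ for large $K$.
\end{proof}

We can now finish the proof of Theorem \ref{thm:speed}. Let $R=K^J$. Since $d\ge\gamma$, \eqref{eq:apriori} shows that $\{0\}$ is $(0,R,H)$-shaded with $H=C\log R$. Let $\tau=K^{-w}R^\eta/H$, which is at least $K^{J\eta-w-1}$ for large $K$. If $A(\tau)\not\subset B_{5R}$, then either $E(0,R,\tau)$ occurs or the origin has a child outside $B_R$ by time $\tau$. The latter has probability at most $C\tau HR^{-\alpha}\le CK^{-w}$. Therefore
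\[
	\BP\big(A(K^{J\eta-w-1})\not\subset B_{5K^J}\big)\le CK^{1-w},
\]
which is summable over the integers $K$. Apply the Borel--Cantelli lemma and, given $r$, take the largest $K$ with $5K^J\le r$. Almost surely $A(cr^{\eta-(w+1)/J})\subset B_r$ for all large $r$. It remains to choose $\eta$ close to $\theta$ and $J$ large. \qed

\subsection{Proof of Proposition \ref{prop:beurling} - Chains with gaps}\label{subsec:beurling}

Here $d=2$ and $\alpha>2$, so $\Phi(s)$ is comparable to $s^2$. Let $\Gamma\subset A$ be the given $s$-chain and let $T_\Gamma$ be its hitting time. We first show that a walk which comes close to $\Gamma$ hits it in spite of the gaps.

\begin{lemma}\label{lem:near}
	For every $\ep>0$ there exists $\delta\in(0,1)$ such that, if $2s\log S\le\delta\rho$, $\rho\le S/2$ and $\dist(x,\Gamma)\le\delta\rho$, then the walk started from $x$ hits $\Gamma$ before leaving $B_\rho(x)$ with probability at least $1-\ep$.
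\end{lemma}

\begin{proof}
	We claim that there are constants $c_0>0$ and $C_3<\infty$ such that
	\begin{equation}\label{eq:onehit}
		\bP^x(T_\Gamma\le C_3\ell^2)\ge c_0\qquad\text{if }2s\log S\le\ell\le S/2\text{ and }\dist(x,\Gamma)\le\ell .
	\end{equation}
	Take $v\in\Gamma$ with $|x-v|\le\ell$, and let $k=\lfloor\ell/(2s)\rfloor$, so that $k\ge\ell/(4s)\ge\frac12\log S$. Some site of $\Gamma$ is at distance at least $S/2$ from $v$. Following the chain from $v$ to that site, we find $v_0,\dots,v_{k-1}\in\Gamma$ with $2is\le|v_i-v|\le(2i+1)s$. Then $|v_i-x|\le2\ell$ and $|v_i-v_j|\ge|i-j|s$. Let $Z$ be the time spent in $\{v_0,\dots,v_{k-1}\}$ during $[0,C_3\ell^2]$. If $C_3$ is large, Lemma \ref{lem:rw}(b) gives $p_t(v_i-x)\ge c\ell^{-2}$ for $C_3\ell^2/2\le t\le C_3\ell^2$, so $\bE^xZ\ge ck$. By Lemma \ref{lem:rw}(c),
	\[
		\bE^{v_i}Z\le C\sum_{j}\log\Big(1+\frac{C_3\ell^2}{(1+|v_i-v_j|)^2}\Big)\le C\log S+C\sum_{j=1}^k\log\Big(1+\frac{Ck^2}{j^2}\Big)\le Ck .
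	\]
	The strong Markov property gives $\bE^xZ\le\bP^x(T_\Gamma\le C_3\ell^2)\max_i\bE^{v_i}Z$, and \eqref{eq:onehit} follows.

	For integers $m,n\ge2$ put $\delta=m^{-n}$, $\ell_i=m^i\delta\rho$ and $t_i=C_3\sum_{0\le j<i}\ell_j^2\le2C_3\ell_i^2/m^2$. By Lemma \ref{lem:rw}(a), outside an event of probability at most $Cn/m^2$ we have $\sup_{t\le t_i}|X_t-x|\le\ell_i/2$ for all $1\le i\le n$. In that case the walk stays in $B_\rho(x)$ until time $t_n$, and $\dist(X_{t_i},\Gamma)\le\ell_i$ for $0\le i<n$. Applying \eqref{eq:onehit} at the times $t_0,\dots,t_{n-1}$, we see that the probability of failure is at most $(1-c_0)^n+Cn/m^2$. Choose $n$ and then $m$ large.
\end{proof}

As in \cite{PRZ}, the estimate for a single annulus comes from the invariance principle.

\begin{lemma}\label{lem:annulus}
	There exists $C_4<\infty$ with the following property. For every $I\ge10$ there is $C(I)<\infty$ such that, if $C(I)s\log S\le\rho\le S/I$ and $x\in B_\rho(y)$, then the exit time $\zeta$ from $B_{I\rho}(y)$ satisfies
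	\[
		\bP^x(\zeta<T_\Gamma)\le C_4I^{-1/2}.
	\]
\end{lemma}

\begin{proof}
	Take $\delta$ from Lemma \ref{lem:near} with $\ep=I^{-1/2}$, and require $C(I)\ge2/\delta$. Let $W$ be a Brownian motion started from $x$ with the same covariance as $X$. By Donsker's theorem, if $C(I)$ and hence $\rho$ is large, we can couple $X$ and $W$ so that with probability at least $1-I^{-1/2}$ they stay within $\delta\rho/2$ of each other until $W$ has moved a distance $I\rho$. The coupling does not involve $\Gamma$.

	Join consecutive sites of $\Gamma$ by segments. This gives a curve from $y$ to distance at least $I\rho$, every point of which is within $s\le\delta\rho/2$ of $\Gamma$. The classical Beurling estimate \cite[Section 3.8]{Lawler} states that planar Brownian motion, started within distance $\rho$ of the initial point of a curve that reaches distance $R$ from that point, gets to distance $R$ without meeting the curve with probability at most $C(\rho/R)^{1/2}$. A linear change of coordinates affects only the constant. So with probability at least $1-CI^{-1/2}$, $W$ meets our curve before reaching distance $I\rho/2$ from $y$.

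	Consequently, with probability at least $1-CI^{-1/2}$, the walk comes within $\delta\rho$ of $\Gamma$ before leaving $B_{I\rho/2+\rho}(y)$. Apply the strong Markov property at the first such time, followed by Lemma \ref{lem:near}, and note that $I\rho/2+2\rho\le I\rho$.
\end{proof}

We iterate this estimate in a form that allows for jumps over many annuli. Since $\beta<1/2$, we can fix $I\ge10$ with $(3I)^\beta C_4I^{-1/2}\le1/4$. Let $C_5\ge\max\{1,C(I)\}$ be a large constant, and put
\[
	\rho(x)=C_5s\log S+|x-y|,\qquad\Theta=\sup_x\frac{u_A(x)}{\rho(x)^\beta}.
\]
Since $A$ is $(y,S,H)$-shaded, $\Theta$ is finite, and
\begin{equation}\label{eq:far}
	\frac{u_A(x)}{\rho(x)^\beta}\le H\Big(\frac{I+1}S\Big)^\beta\qquad\text{if }\rho(x)>S/I .
\end{equation}
Now suppose that $\rho:=\rho(x)\le S/I$, and let $\zeta$ be the exit time from $B_{I\rho}(y)$. As $u_A$ is harmonic outside $A$ and vanishes on $A\supset\Gamma$,
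\[
	u_A(x)\le\bE^x\big[u_A(X_\zeta);\,\zeta<T_\Gamma\big]\le\Theta\,\bE^x\big[\rho(X_\zeta)^\beta;\,\zeta<T_\Gamma\big].
\]
If the step $v$ taken at time $\zeta$ has length at most $I\rho$, then $\rho(X_\zeta)\le3I\rho$. Otherwise $\rho(X_\zeta)\le3|v|$. By Lemma \ref{lem:rw}(c), from any starting point the walk is outside $B_{I\rho}(y)$ at time $C(I\rho)^2$ with probability at least $1/2$, so $\bE^x\zeta\le C(I\rho)^2$. Using Lemma \ref{lem:annulus}, we get
\begin{align*}
	\bE^x\big[\rho(X_\zeta)^\beta;\,\zeta<T_\Gamma\big]&\le(3I\rho)^\beta C_4I^{-1/2}+\bE^x\zeta\sum_{|v|>I\rho}p(v)(3|v|)^\beta\\
	&\le\Big(\frac14+CI^{2+\beta-\alpha}\rho^{2-\alpha}\Big)\rho^\beta .
\end{align*}
Since $\alpha>2$ and $\rho\ge C_5$, this is at most $\rho^\beta/2$ when $C_5$ is large. Thus $u_A(x)/\rho(x)^\beta\le\Theta/2$ whenever $\rho(x)\le S/I$. Together with \eqref{eq:far} this gives $\Theta\le H((I+1)/S)^\beta$, which proves the proposition. \qed

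\appendix
\section{Random walk estimates}\label{sec:app}

We prove Lemma \ref{lem:rw}. For part (a), a step longer than $s$ occurs by time $t$ with probability at most $t/\Phi(s)$. The sum of the remaining steps is a martingale whose second moment at time $t$ is at most $Cts^2/\Phi(s)$, and Doob's inequality applies.

For part (b), let $\psi(\xi)=\sum_yp(y)(1-\cos(\xi\cdot y))$, so that
\[
	p_t(x)=(2\pi)^{-d}\int_{[-\pi,\pi]^d}e^{-t\psi(\xi)}\cos(\xi\cdot x)\,d\xi .
\]
For $0<|\xi|\le1$ the definition of $\Phi$ gives $\psi(\xi)\le C/\Phi(1/|\xi|)$. For $0<|\xi|\le1/d$, by \eqref{eq:p} and the symmetries of the lattice,
\[
	\psi(\xi)\ge c\sum_{0<|y|\le1/(d|\xi|)}\frac{(\xi\cdot y)^2}{|y|^{d+\alpha}}\ge c|\xi|^2\sum_{0<|y|\le1/(d|\xi|)}|y|^{2-d-\alpha}\ge\frac c{\Phi(1/|\xi|)} .
\]
On the rest of $[-\pi,\pi]^d$ we have $\psi\ge c$, because $p$ charges the unit vectors. By \eqref{eq:Phi}, it follows that $\Phi(s)\psi(\xi)\le C$ for $|\xi|\le1/s$ and $\Phi(s)\psi(\xi)\ge c(s|\xi|)^{\gamma/2}$ for $|\xi|\ge1/s$. Hence $p_t(x)\le Cs^{-d}$ for $t\ge\Phi(s)/2$, and
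\[
	p_{\Phi(s)}(0)\ge cs^{-d},\qquad p_{\Phi(s)}(0)-p_{\Phi(s)}(x)\le C|x|^2\int|\xi|^2e^{-\Phi(s)\psi(\xi)}d\xi\le C|x|^2s^{-d-2}.
\]
This proves (b).

Part (b) and $\Phi(s)\le Cs^\gamma$ give $p_t(x)\le C(1+t)^{-d/\gamma}$. For part (c) it remains to show that $p_t(x)\le C|x|^{-d}$. Fix an integer $k\ge2d/\gamma$ and put $r=|x|/(8k)$. We may assume that $r\ge1$ and, by (b), that $t\le\Phi(r)$. Paths with a step longer than $r$ contribute at most
\[
	t\sum_{|y|>r}p(y)p_t(x-y)\le C\Phi(r)r^{-d-\alpha}\le Cr^{-d}.
\]
Any other path from $0$ to $x$ travels a distance of at least $4kr$ during one of the two halves of $[0,t]$. In that half it makes $k$ successive displacements of size more than $r$. By (a), the strong Markov property and the independence of the two halves, these paths contribute at most
\[
	2\big(Ct/\Phi(r)\big)^k\sup_zp_{t/2}(z).
\]
If $t\le\Phi(1)$, this is at most $Cr^{-k\gamma/2}\le Cr^{-d}$. Otherwise $t=\Phi(s)$ for some $s\in[1,r]$, and it is at most $C(s/r)^{k\gamma/2}s^{-d}\le Cr^{-d}$.

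Finally, for $d>\gamma$ part (d) follows by integrating (c) over $t$. For $d\le\gamma$ the upper bound on $\psi$ shows that $\int d\xi/\psi(\xi)=\infty$, so the walk is recurrent. Since $\psi(\xi)\ge c|\xi|^\gamma$,
\[
	\pk(x)=(2\pi)^{-d}\int_{[-\pi,\pi]^d}\frac{1-\cos(\xi\cdot x)}{\psi(\xi)}\,d\xi\le C\int_{[-\pi,\pi]^d}\frac{\min\{1,|x|^2|\xi|^2\}}{|\xi|^\gamma}\,d\xi,
\]
which is at most $C(1+|x|)^{\gamma-d}\log(2+|x|)$. \qed

\end{document}
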